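# The grid theorem for all matroids

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the conjecture of Johnson, Robertson and Seymour on the unavoidable minors of matroids of large branch-width. As a corollary, we prove the conjecture of DeVos, Kwon and Oum on matroids of large branch-depth.

## 1. Introduction

Let $G_n$ be the $n\times n$ grid. The bicircular matroid $BM(G)$ of a graph $G$ has as its independent sets the edge sets in which every component has at most one cycle.

**Theorem 1.** *For every $n$, every matroid of sufficiently large branch-width has a minor isomorphic to $U_{n,2n}$, $M(G_n)$, $BM(G_n)$ or $BM(G_n)^*$.*

This was conjectured by Johnson, Robertson and Seymour (see [4, 6]). All four families have unbounded branch-width, so the theorem characterizes the minor-closed classes of bounded branch-width.

**Previous results.** The graphic case is the grid theorem of Robertson and Seymour [13]. Geelen, Gerards and Whittle [6] proved the conjecture for matroids representable over a fixed finite field, and more generally for matroids with no $U_{2,q+2}$- or $U_{q,q+2}$-minor. In that setting only $M(G_n)$ occurs. Geelen and Kabell [7] proved a related Erdős–Pósa theorem for all matroids, which we use. Theorem 1 assumes neither representability nor a bound on the length of lines. To our knowledge it is new even for matroids representable over $\mathbb Q$.

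Let $F_n$ be the fan, that is, an $n$-vertex path together with a vertex adjacent to all of it.

**Corollary 2.** *For every $n$, every matroid of sufficiently large branch-depth has an $M(F_n)$- or $U_{n,2n}$-minor.*

DeVos, Kwon and Oum [1] conjectured this. Gollin, Hendrey, Mayhew and Oum [9] proved it for matroids of bounded branch-width, for matroids representable over a fixed finite field, and for quasi-graphic matroids.

*Proof.* By [9] we may assume that the branch-width is large, so Theorem 1 applies. A large grid has as graph minors both $F_{n+1}$ and an $(n+1)$-vertex path with a loop at each vertex. The bicircular matroid of the latter is $M(F_{n+1})$. Both $M(F_{n+1})$ and its dual have an $M(F_n)$-minor. ∎

**Method.** Meshulam, Newman and Rabinovich [11] decompose a matroid by repeatedly contracting a circuit. A lemma of Seymour forces the circuits to shrink, so a matroid without long circuits is covered by flats of small rank. We run this process inside a matroid of large branch-width. Sections 3–5 show that, if the four minors are absent, circuits can be contracted at a bounded cost in connectivity. Seymour's lemma then produces long sequences of long circuits (Section 6), and linking these circuits gives a contradiction (Section 7).

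The strategy of either finding a grid or disentangling linkages comes from [2, 6]. Covers by sets of small rank, and thick sets, come from [7, 8].

## 2. Preliminaries

We follow Oxley [12]. Write
$$\nu(X)=|X|-r(X),\qquad \sqcap(X,Y)=r(X)+r(Y)-r(X\cup Y),\qquad \lambda(X)=\sqcap(X,E-X).$$
For disjoint $Q,R$, let $\kappa(Q,R)=\min\{\lambda(U):Q\subseteq U\subseteq E-R\}$. Neither $\lambda$ nor $\kappa$ increases on taking minors. For $U$ disjoint from $A$,
$$\lambda_{M/A}(U)=\lambda_M(U)-\sqcap(U,A).\tag{1}$$
Branch-width is the minimum, over cubic trees with leaf set $E$, of the largest value of $\lambda+1$ on a partition displayed by an edge.

Fix $n\ge2$. Let $\mathcal C$ be the class of matroids with no minor isomorphic to $U_{n,2n}$, $M(G_n)$, $BM(G_n)$ or the dual of one of these. It is closed under minors and duality. Since $M(G_{n+1})^*$ has an $M(G_n)$-minor, it suffices to prove that $\mathcal C$ has bounded branch-width for every $n$.

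All constants may depend on $n$. The words "many", "long" and "large" refer to thresholds that depend only on the parameters in play, never on the matroid.

### Known results

A matroid, or a set in a matroid, is *round* if it is not the union of two subsets of smaller rank. Equivalently, it has no two disjoint cocircuits.

* **(F1)** [7] A matroid in $\mathcal C$ of rank at most $r$ can be partitioned into at most $\operatorname{cov}(r)=4^{nr}$ sets of rank less than $n$. (In rank $n$, every element is spanned by $n-1$ elements of a maximal spanning uniform restriction. In higher rank, contract a nonloop and use induction.)
* **(F2)** [7] There is $\gamma$ such that every round matroid in $\mathcal C$ has rank less than $\gamma$. Indeed, a round matroid of large rank has a $U_{n,2n}$-, $M(K_{n^2})$- or $BM(K_{n^2})$-minor.
* **(F3)** For disjoint $Q,R$ there is $J\subseteq E-(Q\cup R)$, independent in both $M/Q$ and $M/R$, with $\sqcap(Q,R)+\nu_{M/(Q\cup R)}(J)\ge\kappa(Q,R)$. This form of Tutte's linking theorem is the matroid intersection theorem for $M/Q\backslash R$ and $M/R\backslash Q$.
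* **(F4)** (Tutte; see [12].) If $M$ is connected, then $M\backslash e$ or $M/e$ is connected, for every $e$.
* **(F5)** (Seymour; see [3, 11].) If $C$ is a largest circuit of a connected matroid $M$ with at least two elements, then every circuit of $M/C$ is smaller than $C$.
* **(F6)** [10] For $\ell\ge2$, a connected matroid with at least $\ell^2$ elements has a circuit or cocircuit with at least $\ell$ elements.
* **(F7)** [5] If $M$ is minor-minimal with branch-width at least $\theta$, and $k\le\theta-3$, then $\kappa(Q,R)\ge k$ for all disjoint $Q,R$ of size at least $6^k$.

### Rows and columns

Fix a base $B$. Call its elements *rows* and the other elements *columns*. For a set $X$ of rows and a set $Y$ of columns, put
$$\rho(X,Y)=r(Y\cup(B-X))-|B-X|.$$
In a represented matroid this is the rank of a submatrix. For arbitrary sets, $\rho(X,Y)$ means $\rho(X\cap B,Y-B)$.

A row $h$ and a column $p$ are *adjacent* if $\rho(h,p)=1$. This defines the fundamental graph, which is connected exactly when $M$ is. To *discard* an element is to contract it if it is a row and to delete it if it is a column. Discarding does not change $\rho$ on the remaining elements. Let $M[W]$ be obtained by discarding $E-W$. Duality exchanges rows and columns and transposes $\rho$.

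The following facts, and their transposes, follow from the definition and submodularity.

* **(M1)** $\rho(X,\cdot)$ is the rank function of a minor of $M$, and $\rho(\cdot,Y)$ is that of a minor of $M^*$.
* **(M2)** $\rho(X,Y\cup Y')-\rho(X,Y)$ is nondecreasing in $X$.
* **(M3)** If $\rho(X_2,Y_1)=0$, then $\rho(X_1\cup X_2,Y_1\cup Y_2)\ge\rho(X_1,Y_1)+\rho(X_2,Y_2)$.
* **(M4)** $\lambda(U)=\rho(U,E-U)+\rho(E-U,U)$.

### Strips

A *strip of order $k$* is a base together with a partition $(E_0,\dots,E_{m+1})$ of $E$ such that the sets $U_t=E_0\cup\dots\cup E_t$ satisfy
$$\lambda(U_t)=\rho(E_0,E_{m+1})=k\qquad(0\le t\le m).$$
Its *cells* are $E_1,\dots,E_m$. By (M4), $\rho(U_t,E-U_t)=k$ and $\rho(E-U_t,U_t)=0$. Thus no row is adjacent to a column in an earlier part, and $M[E_t]=(M/U_{t-1})|E_t$. A cell is *connected* if this matroid is connected.

Discarding elements of cells, merging consecutive cells, and dualizing while reversing the order all preserve strips.

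Put $\Omega=E_{m+1}$, $\alpha(Y)=\rho(E_0,Y)$ and $\beta(X)=\rho(X,\Omega)$. Say that $X$ *precedes* $Y$ if $X\subseteq U_t$ and $Y\subseteq E-U_t$ for some $0\le t\le m$. Since $\rho(U_t,\Omega)=\rho(U_t,E-U_t)$, (M2) gives the following facts, and likewise their duals for columns and $\alpha$.

* **(S1)** If $X$ precedes $Y$, then $\rho(X,Y\cup\Omega)=\beta(X)$.
* **(S2)** If $X\cup X'$ precedes $Y$ and $\beta(X\cup X')=\beta(X')$, then $\rho(X\cup X',Y)=\rho(X',Y)$.

Suppose $\kappa(Q,R)=k$. A set $U$ is *tight* if $Q\subseteq U\subseteq E-R$ and $\lambda(U)=k$. An element outside $Q\cup R$ is *flexible* if both its deletion and its contraction preserve $\kappa(Q,R)$.

**Lemma 3.**

*(a) Some base has $\rho(Q,R)=k$. With this base, every chain of tight sets from $Q$ to $E-R$ defines a strip.*

*(b) If no element is flexible, every chain of tight sets extends to one that runs from $Q$ to $E-R$ and adds one element at a time.*

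*Proof.* (a) Take $J$ from (F3) and a basis $V$ of $Q$. Extend $V\cup J$ to a base $B$. Then
$$\rho(Q,R)=\sqcap(Q,R\cup(B-V))\ge\sqcap(Q,R\cup J)\ge k.$$
The reverse inequality follows from (M4).

(b) By submodularity, tight sets are closed under union and intersection. For each $e\notin Q\cup R$, removing $e$ in some way lowers $\kappa(Q,R)$. Hence there is a set $U\not\ni e$ such that $U$ and $U+e$ are both tight. It follows that $Q$ and $E-R$ are tight. If $A\subset A'$ are tight and $e\in A'-A$, then $(U\cup A)\cap A'$ and its union with $e$ are tight. So a maximal chain has single-element steps. ∎

## 3. Two excluded configurations

**Lemma 4.** *Let a connected matroid $N$ be a quotient of both $N_1$ and $N_2$, where $r(N_1)=r(N_2)=r(N)+1$. Then some circuit of $N$ is independent in both $N_1$ and $N_2$.*

*Proof.* If $|E(N)|\le2$, then $N$ is a circuit and both $N_i$ are free. Otherwise we use induction.

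If some $N/e$ is connected, take a circuit $C$ of $N/e$ that is independent in both $N_i/e$. Then $C+e$ contains the required circuit.

If not, every $N\backslash e$ is connected, by (F4). Each $N_i$ has at most one coloop, since two coloops $e,f$ would make $f$ a coloop of $N\backslash e$. Delete an element that is a coloop of neither $N_i$, and apply induction. ∎

**Lemma 5.** *For all $d,k$ there is $m$ such that no matroid in $\mathcal C$ has a strip of order $k$ with $m$ connected cells satisfying $\alpha(E_t)\ge\gamma+dn$ for all $t\in[m]$ and $\rho(E_s,E_t)\le d$ for $1\le s<t\le m$.*

*Proof.* Consider a long such strip. By (F1), partition the rows into at most $\operatorname{cov}(k)$ classes with $\beta<n$. For $s<t$, at most $d$ rows of $E_s$ span $E_s$ in $\rho(\cdot,E_t)$. By Ramsey's theorem, after discarding cells, we may assume that these rows always come from the same $d$ classes. Then (S1) gives
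$$\rho(E_1\cup\dots\cup E_{t-1},E_t)\le dn.\tag{2}$$

We process the cells in order. Before step $t$ we have a basis $I$ of $E_1\cup\dots\cup E_{t-1}$ in $M/E_0$, and a set $K=\{v_1,\dots,v_{t-1}\}$ with $v_s\in E_s-I$. In $M'=M/I$, the set $K$ is spanned by $E_0$, so it has rank at most $k$. Later enlargements of $I$ do not change $M'|K$. Let $N=M[E_t]=(M'/E_0)|E_t$.

*Claim. Some circuit of $N$ is independent in $M'/T$ for every round set $T$ of $M'|K$.*

Suppose not. Then $(M'/K)|E_t=N$. Since $I$ is skew to $E_0$, submodularity gives
$$\sqcap_{M'}(K,E_t)=r_{M'}(E_t)-r(N)\ge\big(r_M(E_t)-r(N)\big)-\big(r_{M/E_0}(E_t)-r(N)\big).$$
The first bracket is $\alpha(E_t)$ and the second is the left side of (2). So $\sqcap_{M'}(K,E_t)\ge\gamma$.

Let $K_0$ be a basis of $K$ in $M'/E_t$. Then $(M'|K)/K_0$ has rank at least $\gamma$. By (F2), $K$ is the union of two hyperplanes $K_1,K_2$ of $M'|K$ that contain $K_0$. As $K_0\cup E_t$ spans $K$, each $(M'/K_i)|E_t$ has rank $r(N)+1$. Every round subset of $K$ lies in $K_1$ or in $K_2$, so Lemma 4 gives a contradiction. This proves the claim.

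Take such a circuit $C$ and choose $v_t\in C$. Extend $C-v_t$ to a base of $N$, and add this base to $I$. In the new contraction, $v_t$ is not spanned by any round subset of $\{v_1,\dots,v_{t-1}\}$.

We obtain a long sequence in a matroid of rank at most $k$. By Ramsey's theorem, some $2k+1$ of its terms form a uniform matroid. The first $2k$ of these are round and span the last, a contradiction. ∎

**Lemma 6.** *There is $a$ such that no matroid in $\mathcal C$ has, with respect to any base, rows $h_{i,t}$ $(i,t\in[a])$ and columns $p_{i,t}$ $(2\le i\le a,\ t\in[a])$ with both of the following properties.*

1. *Among these rows, $p_{i,t}$ is adjacent exactly to the $h_{i-1,s}$ and $h_{i,s}$ with $s\le t$.*
2. *$\rho(\{h_{i,t},h_{i,t+1}\},\{p_{j,s}:2\le j\le a,\ s>t\})\le1$ for all $i$ and all $t<a$.*

*Proof.* Discard all other elements, obtaining $N$. Regard its elements as edges on the vertex set $[a]^2$. The edge $h_{i,1}$ is a loop at $(i,1)$. For $t\ge 2$, $h_{i,t}$ joins $(i,t-1)$ to $(i,t)$. The edge $p_{i,t}$ joins $(i-1,t)$ to $(i,t)$. This is a grid with a loop at the left end of each horizontal line.

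No edge at a vertex $v=(i,t)$ is spanned by the edges not at $v$. For $t=a$, the edges at $v$ form a fundamental cocircuit. For $t<a$, contract all rows except $h_{i,t}$ and $h_{i,t+1}$. Each column not at $v$ is adjacent to neither row or to both, and those adjacent to both are parallel. Each column at $v$ is parallel to $h_{i,t}$. The assertion follows.

Consequently:

* (i) a pendant edge of a subgraph is a coloop of the corresponding restriction of $N$;
* (ii) a subgraph with $s$ vertices has rank at most $s$;
* (iii) the loops of the graph form an independent set of $N$.

For (ii), add the missing vertices one at a time, each with an edge to a vertex already present. Each raises the rank, and $r(N)=a^2$.

By the product Ramsey theorem, we can keep many horizontal lines, with their loops, and many vertical lines, so that the rectangles they bound are all dependent or all independent. Delete everything else and suppress subdividing vertices by contraction. Properties (i)–(iii) persist. We now have a large grid in which each horizontal line continues leftwards to its own loop.

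*All rectangles dependent.* The horizontal lines and the first vertical line form a spanning tree of the grid, and this tree spans every other grid edge in $N$. Forests are independent by (i). An independent cycle would extend by pendant edges to an independent set larger than a spanning tree. So all cycles are dependent, and we have the cycle matroid of a large grid.

*All rectangles independent.* Fix $L>2^{2n^2}$. Cut the grid into horizontal bands, and cut the bands into vertex-disjoint bricks of width $2L$, with consecutive bands offset by $L$. Overlapping bricks in consecutive bands are joined by $L$ vertical edges, and the overlap graph contains $G_n$.

In each brick $v$, take the tree formed by its horizontal edges and its left side. Take one further edge $e_v$ that closes a unit square with this tree. With tall enough bands, we can arrange that no two of these squares meet the same horizontal line. Let $T$ be the union of the trees.

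Join each square to a loop vertex along one of its horizontal lines. The resulting subgraphs are vertex-disjoint, and by (i) and (ii) each spans its loop. Spanning trees of these subgraphs, together with these loops, form an independent set by (i) and (iii). This set has the same size as the union of the subgraphs, so that union is independent. Hence the union of the squares is independent, and by (i) the elements $e_v$ are independent in $N/T$.

Work in $N/T$. By (ii), the $L$ edges between overlapping bricks $u,v$ lie on the line spanned by $e_u$ and $e_v$. By (i) and the independence of rectangles, they are distinct points, different from $e_u$ and $e_v$.

For each edge $uv$ of $G_n$ in turn, choose one of these points. A $u$–$v$ path of previously chosen points spans at most one point of the line. Otherwise it would span $e_w$ for all its vertices $w$, which is impossible by rank. So we can keep every cycle independent.

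Vertex-disjoint subgraphs of $G_n$ are then skew, pendant edges are coloops, and a subgraph with $s$ vertices has rank at most $s$. The chosen points therefore form $BM(G_n)$. ∎

## 4. Strips with connected cells

**Proposition 7.** *There is $g_0$ such that for every $k$ there is $m$ with the following property. No matroid in $\mathcal C$ has a strip of order $k$ with $m$ connected cells, each satisfying $\alpha(E_t)\ge g_0$.*

It is essential that $g_0$ does not depend on $k$.

*Proof.* With $a$ from Lemma 6, put
$$\ell=n(2a+1),\quad c=\gamma+n,\quad d=nc^{2\ell},\quad g_0=\gamma+dn,$$
$$q=n\operatorname{cov}((n+1)(\ell+1)),\quad \tau=2^{q+\ell+2}.$$
Suppose we have a long strip as in the statement.

**Step 1: reduction to single-element cells.** By Ramsey's theorem and Lemma 5, we may assume that $\rho(E_s,E_t)\ge d$ for all cells with $s<t$. Discard all of $E_{2t}$ except a set $Y_t$ of $d$ columns with $\rho(E_{2t-1},Y_t)=d$.

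Put $Q=E_0$ and $R=\Omega$. The set $Y_t$ is independent and spanned by $U_{2t-1}$, so (1) gives
$$\kappa_{M/Y_t}(Q,R)\le k-d.\tag{3}$$
Merge $E_{2t-1}$ and $Y_t$ into a *block*. The *piece* of a block is the matroid obtained by contracting everything before the block and restricting to the block. All pieces are connected.

While a flexible element exists, delete or contract it so that its piece stays connected, using (F4). The element is neither a loop nor a coloop of its piece, so the other pieces do not change. Inequality (3) persists. It shows that no element of $Y_t$ is ever flexible, since each contraction lowers $\kappa$ by at most one.

By Lemma 3, with a new base we now have a strip whose cells are single elements. The blocks are intervals $P$ with $M[P]$ connected. In $M[(Q\cap B)\cup Y_t\cup(R-B)]$, the set $Q\cap B$ is spanning, $R-B$ has rank $k$, and $Y_t$ has rank $\alpha(Y_t)$. Hence $\kappa_{M/Y_t}(Q,R)\ge k-\alpha(Y_t)$. By (3), every block has $\alpha\ge d$.

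For the rest of this proof, unqualified *rank* and *span* refer to $\beta$ for rows and to $\alpha$ for columns.

**Step 2: small neighbourhoods.** Suppose that many disjoint intervals each contain a row whose neighbours in that interval have rank at least $c$. Keeping only these stars as cells contradicts Lemma 5 with $d=1$. The dual statement also holds. So we may restrict attention to an interval of many blocks within which every neighbourhood has rank less than $c$.

Within this interval,
$$\text{the neighbours of a set of rows of rank }r\text{ have rank at most }cr,\tag{4}$$
and dually. To see this, choose a basis of the set greedily from left to right. Each row of the set is spanned by basis rows no later than itself. By (S2), each of its neighbours is adjacent to a basis row.

**Step 3: thick classes.** By (F1), partition the rows and the columns of the interval into at most $2\operatorname{cov}(k)$ *classes* of rank less than $n$. Divide the interval into $b=3q+2a+5$ *segments*, each consisting of many blocks. Write $F^s$ for the part of $F$ in segment $s$. We may assume the following *thickness* property:

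> For every class $F$ and every $s$, the set $F^s$ is not a union of $\tau$ sets of rank less than that of $F$.

If this fails, restrict attention to segment $s$, split $F^s$ accordingly, and subdivide into segments again. This lowers $\sum_F(\tau+1)^{\operatorname{rank}F}$, so the number of repetitions is bounded in terms of $k$. Note that thickness implies that $F^s$ spans $F$.

For a union $H$ of row classes and a union $F$ of column classes, put $\sigma(H,F)=\rho(H^1,F^b)$. All elements chosen below lie in segments $2,\dots,b-1$. By (S2), if $X\subseteq H$ precedes $Y\subseteq F$ in these segments, then $\rho(X,Y)\le\sigma(H,F)$, with equality if $X$ spans $H$ and $Y$ spans $F$.

Let $\Gamma$ be the bipartite graph on the classes in which $HF$ is an edge when $\sigma(H,F)>0$. A row *sees* $F$ if it has a neighbour in $F^b$. A column *sees* $H$ if it has a neighbour in $H^1$. By (S2), the following statements and their duals hold.

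> $(*)$ If $HF$ is an edge of $\Gamma$, the rows of $H^s$ that do not see $F$ do not span $H$. If a row sees $F$ and precedes $F^s$, its non-neighbours in $F^s$ do not span $F$.

If $HF$ is an edge, then by $(*)$ and thickness, $F$ is spanned by neighbours of $H$, and $H$ by neighbours of $F$. By (4), the classes at distance $i$ from a given class therefore have total rank at most $nc^i$.

The classes meeting a block in segment $2$ lie in one component of $\Gamma$, and their columns have rank at least $d>\sum_{i<2\ell}nc^i$. Hence $\Gamma$ has an induced path
$$H_0,F_1,H_1,\dots,F_\ell,H_\ell$$
in which the $H_i$ are row classes.

**Step 4: $\beta(H_0\cup\dots\cup H_\ell)<\ell+n$.** Suppose otherwise. Work from left to right in rounds $t=0,1,\dots,q$, each using three new segments.

* In the first segment, if $t\ge1$, pick rows $h_{i,t}\in H_i$ for $0\le i\le\ell$, with $h_{i,t}$ seeing $F_i$ when $i\ge1$.
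* Leave the second segment spare.
* In the third, pick columns $p_{i,t}\in F_i$ for $1\le i\le\ell$ that see $H_{i-1}$ and $H_i$ and, if $t\ge1$, are adjacent to $h_{i,t}$. This is possible by $(*)$ and thickness.

Let $P_t$ be the set of columns picked in rounds up to $t$, with $P_{-1}=\emptyset$. Let $R_t=\{h_{i,s}:1\le i\le\ell,\ 1\le s\le t\}$. By (M3), $\rho(R_t,P_t)=\ell t$. We pick the rows so as to maintain this invariant:

> For every $I\subseteq[t]$ with $|I|\le n$, the set $R_t\cup\{h_{0,s}:s\in I\}$ is independent in $\rho(\cdot,P_t\cup\Omega)$.

Suppose round $t$ is complete. Fix such an $I$, and let $S$ be the corresponding set of rows. On the rows of the next segment, define the matroid rank function
$$\mu_I(X)=\rho(S\cup X,P_t\cup\Omega)-|S|.$$
For $J\subseteq\{0,\dots,\ell\}$, let $X$ be the part of $\bigcup_{i\in J}H_i$ in that segment. We show that
$$\mu_I(X)\ge|J|,\quad\text{provided that }|J|\le\ell\text{ or }|I|<n.\tag{5}$$

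If $|J|=\ell+1$, then (M3) gives $\mu_I(X)\ge\ell t+\beta(X)-|S|\ge\ell+n-|I|$, as required.

Otherwise, let $X'$ be the part of $\bigcup_{i\in J}H_i$ in the spare segment of round $t$, and let $Y=P_t-P_{t-1}$. By (S1) and (M2), adding $Y$ to $P_{t-1}\cup\Omega$ does not raise $\rho(S\cup X',\cdot)$. Using submodularity, this observation, (M2) and (M3) in turn,
$$\begin{aligned}
\mu_I(X)&\ge\rho(S\cup X'\cup X,P_t\cup\Omega)-\rho(S\cup X',P_t\cup\Omega)\\
&\ge\rho(S\cup X'\cup X,P_t\cup\Omega)-\rho(S\cup X'\cup X,P_{t-1}\cup\Omega)\\
&\ge\rho(X'\cup X,Y\cup\Omega)-\beta(X'\cup X)\\
&\ge\rho(X',Y).
\end{aligned}$$
Here we also used $\rho(X'\cup X,P_{t-1})=0$, $\rho(X,Y)=0$ and $\beta(X)=\beta(X'\cup X)$.

Choose $j\notin J$. For $i\in J$, pair $H_i$ with $p_{i+1,t}$ if $i<j$, and with $p_{i,t}$ if $i>j$. Each of these columns has a neighbour in the corresponding part of $X'$. The pairing is triangular because the path is induced. So $\rho(X',Y)\ge|J|$ by (M3), which proves (5).

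Now replace the parts of $H_0,\dots,H_\ell$ in the next segment by single rows, one at a time, preserving all the inequalities (5). When replacing $H_i$, consider each inequality that involves $i$, and the union of the other $|J|-1$ sets in it. If this union has $\mu_I$-rank exactly $|J|-1$, we must avoid its $\mu_I$-closure.

The part of $H_i$ in that closure does not span $H_i$, because within the segment $\beta$-spanning implies $\mu_I$-spanning. There are at most $2^{q+\ell}$ such closures. We must also avoid the rows that do not see $F_i$. Thickness provides a suitable row, and the invariant is maintained.

After round $q$, restrict $\rho(\cdot,P_q\cup\Omega)$ to the picked rows and contract $R_q$. This is a matroid in $\mathcal C$ on $h_{0,1},\dots,h_{0,q}$, of rank at most $\ell+n(\ell+1)$, in which any $n$ elements are independent. By the choice of $q$, this contradicts (F1).

**Step 5: the grid.** Call $H_i$ $(1\le i<\ell)$ *loose* if $\sigma(H_i,F_i\cup F_{i+1})\ge2$. Call $F_j$ *loose* if $\sigma(H_{j-1}\cup H_j,F_j)\ge2$.

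Suppose $H_i$ and $F_j$ are loose and $j\ge i+2$. Apply (M3) to the pairs
$$(H_i,\,F_i\cup F_{i+1}),\qquad (H_s,\,F_{s+1})\ \ (i<s<j-1),\qquad (H_{j-1}\cup H_j,\,F_j).$$
This gives $\sigma(H_i\cup\dots\cup H_j,\ F_i\cup\dots\cup F_j)\ge(j-i+1)+1$.

Split $[\ell]$ into $n$ intervals of length $2a+1$. Suppose each has a loose row class among its first $a$ indices and a loose column class among its last $a$. Then (M3) gives $\sigma(H_1\cup\dots\cup H_\ell,F_1\cup\dots\cup F_\ell)\ge\ell+n$, contrary to Step 4 and (S1).

So there are $a$ consecutive row classes, or $a$ consecutive column classes, none of which is loose. By duality, assume that they are row classes.

Carry out $a$ rounds from left to right. In each round, first pick from each of these classes $H_i$ a row that sees $F_i$. Then, in a later segment, pick from each intervening column class a column that sees both of its neighbouring row classes.

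Since $\sigma(H_i,F_i\cup F_{i+1})=1$, (S2) shows that a picked row of $H_i$ spans $H_i^1$ in $\rho(\cdot,Y)$, where $Y$ is the part of $F_i\cup F_{i+1}$ in the later segments. The row is therefore adjacent to every later picked column of $F_i\cup F_{i+1}$. Both conditions of Lemma 6 hold, a contradiction. ∎

## 5. Contracting at bounded cost

Put $g=2ng_0$.

**Proposition 8.** *For all $k,s$ there is $m$ with the following property. Let $M\in\mathcal C$, let $U_0\subset\dots\subset U_m$ satisfy $\lambda(U_t)\le k$, and let $Z$ meet every $U_t-U_{t-1}$. Then some $A\subseteq U_m-U_0$ has $\lambda(A)\le g$ and $|A\cap Z|\ge s$.*

*Proof.* Use induction on $k$. Cut the chain into many long, disjoint subchains. If each has a set with $\lambda<k$ between its first and last members, apply induction to those sets. This case cannot occur when $k=0$.

Otherwise some subchain defines a strip of order $k$, by Lemma 3(a). Merge cells so that there are still many cells and each contains many elements of $Z$. By Proposition 7 and its dual, there is a cell $E_t$ such that every component of $M[E_t]$ has $\alpha<g_0$ and $\beta<g_0$.

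By (F1), partition the columns into at most $\operatorname{cov}(k)$ classes with $\alpha<n$, and the rows into at most $\operatorname{cov}(k)$ classes with $\beta<n$. The columns of each component are $\alpha$-spanned by at most $g_0$ classes, and its rows are $\beta$-spanned by at most $g_0$ classes. Call this choice of classes the *type* of the component.

The number of types is bounded in terms of $k$. So for some type, the union $A$ of the components of that type contains $s$ elements of $Z$. By (M4) and (S1), $\lambda(A)=\alpha(A)+\beta(A)\le g$. ∎

Write $\kappa(Q,R\mid F)=\kappa_{M/(F-Q-R)}(Q,R)$.

**Lemma 9.** *For all $k,s,u$ there is $f(k,s,u)$ with the following property. Let $F,X$ be disjoint sets in $M\in\mathcal C$ with $\nu_{M/F}(X)\ge f(k,s,u)$. Suppose we are given at most $u$ pairs $(Q,R)$ of disjoint sets, each with $|(Q\cup R)-F|\le u$ and $\kappa(Q,R\mid F)\ge k$. Then some $X'\subseteq X$, disjoint from all these sets, satisfies $\nu_{M/F}(X')\ge s$ and $\kappa(Q,R\mid F\cup X')\ge k-g$ for every given pair.*

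*Proof.* Remove from $X$ the at most $u^2$ elements that lie in the pairs. The conclusion about $\kappa$ passes to subsets of $X'$, so we may treat the pairs one at a time. For one pair, contract $F-Q-R$. Nullities in $M/F$ and in $M/(F\cup Q\cup R)$ differ by at most $u$. It therefore suffices to treat a single pair with $F=Q\cup R$.

By Lemma 3(a), there are $k$-element sets $Q'\subseteq Q$ and $R'\subseteq R$ with $\kappa(Q',R')=k$. For as long as this equality can be preserved, contract elements of $X\cup(F-Q'-R')$ and delete elements outside $X\cup F$. Call the result $M'$, and let $C$ be the contracted set.

If $\nu_{M/F}(X\cap C)\ge s$, take $X'=X\cap C$. Otherwise, in $M/F$, extend a basis of $X\cap C$ to a basis $I$ of $X$. Then $Z=X-C-I$ is large.

No element of $M'$ is flexible for $(Q',R')$. By Lemma 3(b) and Proposition 8, some $A\subseteq E(M')-Q'-R'$ has $\lambda_{M'}(A)\le g$ and $|A\cap Z|\ge s+g$. Put $X'=X\cap(A\cup C)$. By (1),
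$$\kappa_{M/X'}(Q,R)\ge\kappa_{M'/A}(Q',R')\ge k-g.$$

The matroid $N=(M/(F\cup C))|(X-C)$ is a minor of $M'$ with base $I-C$. Since $\lambda_N(A\cap X)\le g$, we have $r_N(A\cap X)\le|A\cap I|+g$. Hence
$$\nu_{M/F}(X')\ge\nu_N(A\cap X)\ge|A\cap Z|-g\ge s.\qquad∎$$

## 6. Long chains of long circuits

A *$(j,m)$-chain* is a sequence $C_1,\dots,C_m$ in which each $C_i$ is a circuit of $M/(C_1\cup\dots\cup C_{i-1})$ with at least $j$ elements. Such sequences are the root-to-leaf paths of the decomposition in [11], except that our circuits need not be largest.

The union of a chain has nullity $m$. A circuit contained in this union contains the last $C_i$ that it meets. If a minor of $M$ has a $(j,m)$-chain, then so does $M$: lift the first circuit to a circuit of $M$ and use induction.

**Proposition 10.** *For all $\ell\ge2$ and $m$, if $M\in\mathcal C$ has sufficiently large branch-width, then $M$ or $M^*$ has an $(\ell,m)$-chain.*

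*Proof.* Let $\mathcal D$ be the minor-closed class of those $M\in\mathcal C$ for which neither $M$ nor $M^*$ has such a chain. Suppose that $\mathcal D$ has unbounded branch-width.

Let $\mathcal D_i$ consist of the matroids $M/(P_1\cup\dots\cup P_i)$, where $M\in\mathcal D$ and each $P_t$ is a connected restriction of $M/(P_1\cup\dots\cup P_{t-1})$ with at least $\ell^2$ elements. This class is minor-closed, since contracting a set that is independent in $M/(P_1\cup\dots\cup P_i)$ does not change these restrictions.

By (F6), each of these restrictions has a circuit or cocircuit of size at least $\ell$. If $m$ of them have such a circuit, then $M$ has an $(\ell,m)$-chain. If $m$ have such a cocircuit, then, reversing the order, $M^*$ has one. So $\mathcal D_{2m}$ is empty.

Let $\mathcal E=\mathcal D_i$, with $i$ largest such that $\mathcal D_i$ has unbounded branch-width. There is then $\theta_0$ with the following property.

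> $(\dagger)$ If $M\in\mathcal E$ and $M|P$ is connected with $|P|\ge\ell^2$, then $M/P$ has branch-width at most $\theta_0$.

We prove by induction on $j$ that, for each $m'$, all members of $\mathcal E$ of sufficiently large branch-width have a $(j,m')$-chain. For $j=\ell$ this is a contradiction. For $j=1$ it holds because large branch-width forces large nullity. The inductive step follows by iterating the next claim.

*Claim. For each $\theta\ge\theta_0$, every member of $\mathcal E$ of sufficiently large branch-width has a minor $M$ with a circuit $C$ such that $|C|>j$ and $M/C$ has branch-width greater than $\theta$.*

Put $t=6^{\theta+2g}$, $u=2^{3t+1}$ and $k=f(\theta+g,1,u)$. Take $M$ minor-minimal subject to a sufficiently large lower bound on its branch-width. Fix a set $T$ of $3t+1$ elements, and call a bipartition of $T$ *balanced* if both parts have more than $t$ elements.

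By (F7), every balanced bipartition has $\kappa\ge\theta+2g$. Every branch-decomposition of a minor containing $T$ displays a partition that is balanced on $T$. So a minor in which all these values of $\kappa$ are at least $\theta$ has branch-width greater than $\theta$.

By induction, $M$ has a long chain of circuits of size at least $j$. Apply Lemma 9 to its union, with $F=\emptyset$ and with the balanced bipartitions as the pairs. We get a set $X$ of large nullity, disjoint from $T$, such that these pairs have $\kappa\ge\theta+g$ in $M/X$. Every circuit in $X$ has size at least $j$, and we may assume that $M|X$ has no coloops.

By $(\dagger)$, each component of $M|X$ has fewer than $\ell^2$ elements. So $X$ splits into two unions of components $Q$ and $R$, each of size at least $6^k$. They are skew, and $\kappa(Q,R)\ge k$ by (F7). Take $J$ from (F3), so that $\nu_{M/X}(J)\ge k$. Lemma 9 with $F=X$ gives a circuit $J'\subseteq J$ of $M/X$ such that $M/(X\cup J')$ has branch-width greater than $\theta$.

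Extend $J'$ to a circuit of $M$ inside $X\cup J'$. This circuit meets both $Q$ and $R$, because $J'$ is independent in $M/Q$ and in $M/R$. Hence one component of $M|(X\cup J')$ contains circuits $C_1\subseteq Q$ and $C_2\subseteq R$.

Both have size at least $j$, and $C_2$ remains a circuit after contracting $C_1$. By Seymour's lemma (F5), this component has a circuit $C$ with $|C|>j$. Since $M/C$ has $M/(X\cup J')$ as a minor, the claim follows. ∎

## 7. Proof of Theorem 1

Put $w=g+1$, and suppose that $\mathcal C$ has unbounded branch-width.

**Lemma 11.** *For every $p$, some $M\in\mathcal C$ has a base, disjoint sets of rows $R_1,\dots,R_p$, and distinct columns $y_1,\dots,y_p$ with the following properties.*

1. *$y_c$ is adjacent to every row of $R_c$, and to no row of $R_{c'}$ for $c'>c$.*
2. *For all $c<c'$ there is a set $Y_{cc'}$ of $w$ columns, avoiding $y_1,\dots,y_p$, with $\rho(R_c,Y_{cc'})=\rho(R_{c'},Y_{cc'})=w$.*

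*Proof.* Let $z=\binom p2$. Put $k_{z+1}=1$, and choose $k_z,\dots,k_1$ so that
$$k_j\ge\max\{k_{j+1}+g,\ f(k_{j+1}+g,w,z)+p\}.$$
Let $k=k_1+pg$.

By (F7) and Proposition 10, after dualizing if necessary, some $M\in\mathcal C$ has a $(6^k+1,m)$-chain $C_1,\dots,C_m$, with $m$ as large as we wish, and has $\kappa\ge k$ between any two disjoint sets of size $6^k$. Choose $x_i\in C_i$ and $T_i\subseteq C_i-x_i$ with $|T_i|=6^k$. Split $[m]$ into consecutive intervals $I_1,\dots,I_p$, each large in terms of $k$, $p$ and the sizes of the later intervals.

*Choosing the sets $R_c$.* Before step $c$, let $F=R_1\cup\dots\cup R_{c-1}$, and let $S$ be the union of the $C_i$ with $i\in I_1\cup\dots\cup I_{c-1}$. We maintain two conditions:

* $F$ is an independent subset of $S$;
* any two sets among $R_1,\dots,R_{c-1}$ and the $T_i$ with $i\in I_c\cup\dots\cup I_p$ have $\kappa(\cdot,\cdot\mid F)\ge k-(c-1)g$.

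Let $X$ consist of a basis of $S-F$ in $M/F$ together with all $C_i$ for $i\in I_c$. Then $\nu_{M/F}(X)=|I_c|$. Apply Lemma 9 to those of the above pairs that involve no $T_i$ with $i\in I_c$. We obtain a circuit $C\subseteq X$ of $M/F$ whose contraction keeps each of their values at least $k-cg$.

This circuit meets some $C_i$ with $i\in I_c$, and it contains the last such $C_i$. Put $y_c=x_i$ and $R_c=C-x_i$. Since $T_i\subseteq R_c$, the pairs involving $R_c$ inherit their bound from the pairs involving $T_i$. Both conditions persist. Property 1 will hold for any base containing $R_1\cup\dots\cup R_p$.

*Choosing the sets $Y_{cc'}$.* Start with $F=R_1\cup\dots\cup R_p$. Process the $z$ pairs in turn, enlarging the independent set $F$. Before step $j$, every unprocessed pair has $\kappa(R_c,R_{c'}\mid F)\ge k_j$.

For the current pair, apply (F3) in $M/(F-R_c-R_{c'})$, where $R_c$ and $R_{c'}$ are skew. This gives a set $J\subseteq E-F$ that is independent in both $M/(F-R_c)$ and $M/(F-R_{c'})$, with $\nu_{M/F}(J)\ge k_j$. Remove $y_1,\dots,y_p$ from $J$. By Lemma 9, some $J'\subseteq J$ has $\nu_{M/F}(J')\ge w$ and leaves every other unprocessed pair with $\kappa(\cdot,\cdot\mid F\cup J')\ge k_{j+1}$.

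Add to $F$ a basis of $J'$ in $M/F$, and let $Y_{cc'}$ consist of $w$ other elements of $J'$. For the new $F$, the set $Y_{cc'}$ is spanned by $F$, and it is independent in both $M/(F-R_c)$ and $M/(F-R_{c'})$. So property 2 holds for this pair in any base containing $F$.

At the end, extend $F$ to a base. ∎

Apply Lemma 11 with $p$ large. Call the indices $c\le w$ *hubs* and the other indices *petals*. For each petal $i$, form a set $W_i$ consisting of $y_i$ and, for each hub $c$:

* the columns $Y_{ci}$;
* $w$ rows of $R_c$ on which $Y_{ci}$ has rank $w$;
* $w$ rows of $R_i$ on which $Y_{ci}$ has rank $w$.

Then $|W_i|\le3w^2+1$.

We select petals one at a time. Let $U_t$ be the union of $\{y_1,\dots,y_w\}$ and the sets $W_i$ of the first $t$ selected petals. Given $U_t$, apply (F1) to the matroids $\rho(U_t,\cdot)$ and $\rho(\cdot,U_t)$. Keep a largest family of the remaining petals whose sets $W_i$ meet exactly the same classes, and select the next petal from this family.

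The fraction of petals kept is bounded below in terms of $t$. So for large $p$ we can select as many petals as we wish, say $m+w$. In $N=M[U_{m+w}]$, (M4) gives
$$\lambda_N(U_t)\le n(3w^2+1)\qquad\text{for all }t.$$

Take $m$ from Proposition 8 for this bound and $s=w$. Apply the proposition in $N$ to $U_0\subset\dots\subset U_m$, with $Z$ the set of columns $y_i$ of the selected petals. We get $A\subseteq U_m$ with $\lambda_N(A)\le g$ that contains $w$ of these columns. It also misses the last $w$ of them.

For each hub or selected petal $c$, let $S_c=(R_c\cup\{y_c\})\cap E(N)$. By property 1, each $S_c$ is a star in the fundamental graph, and $\rho(S_{c'},S_c)=0$ for $c<c'$. By (M3) and (M4), $\lambda_N(A)$ is at least the number of sets $S_c$ that meet both $A$ and its complement. So at most $g=w-1$ of them are split.

Hence there are an unsplit hub, an unsplit petal inside $A$, and an unsplit petal outside $A$. In particular, for some hub $c$ and some selected petal $i$, the sets $S_c$ and $S_i$ lie on opposite sides of $(A,E(N)-A)$.

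The columns $Y_{ci}$ are independent in both $\rho(S_c,\cdot)$ and $\rho(S_i,\cdot)$. By (M4),
$$\lambda_N(A)\ge|Y_{ci}-A|+|Y_{ci}\cap A|=w>g.$$
This contradiction shows that $\mathcal C$ has bounded branch-width, and proves Theorem 1. ∎
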